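\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb,fullpage,tcolorbox}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{claim}[theorem]{Claim}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{open}[theorem]{Open problem}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\ip}[1]{\langle{#1}\rangle}
\newcommand{\sign}{\operatorname{sign}}
\newcommand{\A}[1]{\mathcal{A}_{#1}}
\newcommand{\restate}[2]{\medskip\noindent{\bf #1 (restated).} {\sl #2}\medskip}

\title{A simple construction of optimal linear decision trees for $k$-SUM}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Kane, Lovett and Moran proved that $k$-SUM on $n$ real numbers has a comparison
decision tree of depth $O(kn\log^2 n)$, as a case of a general theorem on point
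location. We give a simpler, self-contained proof of their theorem. Our tree
scans the hyperplanes once, in a fixed order, and inserts into a sorted list each
one whose sign is not yet implied. A single counting argument shows that some
order works for all inputs. It replaces both the sampling lemma and the
double-sampling derandomization of the original proof.

The simpler proof also gives a better bound. A set $H$ of inference dimension $d$
needs only $O(d\log|H|)$ queries. For fixed $k$ this solves $k$-SUM with
$O(n\log n)$ queries, which is optimal, and which Kane, Lovett and Moran
conjectured for $k=3$.
\end{abstract}

\section{Introduction}

We revisit the linear decision trees of Kane, Lovett and Moran~\cite{KLM} for
$k$-SUM, sumset sorting and SUBSET-SUM. As in their work, all three are treated
through one geometric question. Logarithms are in base $2$.

\paragraph{The point-location problem.}
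A finite nonempty set $H\subset\R^n$ is fixed. For an unknown $x\in\R^n$ we wish
to find
\[
\A{H}(x):=\bigl(\sign\ip{h,x}: h\in H\bigr)\in\{-,0,+\}^H,
\]
that is, the position of $x$ relative to each hyperplane $h^\perp$.

\paragraph{Linear decision tree.}
Such a tree learns about $x$ by adaptively asking for $\sign\ip{v,x}$, for
vectors $v$ of its choice. Its depth is the number of queries in the worst case,
and all other computation is free. A query is \emph{$s$-sparse} when $v$ has at
most $s$ nonzero entries.

\paragraph{Comparison decision tree.}
Here $v$ must be either some $h\in H$ (a \emph{label query}) or a difference
$h-h'$ with $h,h'\in H$ (a \emph{comparison query}). We call $\ip{h,x}$ the
\emph{value} of $h$. A label query compares $h$ with the zero vector, so every
query compares the values of two elements of $H\cup\{0\}$.

\subsection{Results}

We begin with the applications. Each follows from Corollary~\ref{cor:general}
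below, which gives depth $O(n\log(2w)\log|H|)$ for integer vectors of $\ell_1$
norm at most $w$. All our trees are deterministic.

\subsubsection{$k$-SUM}

The question is whether some $k$ of the $n$ coordinates of $x$ add up to zero.
The answer can be read from $\A{H}(x)$, where $H$ consists of the $0/1$ vectors
with $k$ ones. Here $w=k$ and $|H|\le n^k$.

\begin{theorem}\label{thm:ksum}
For $1\le k\le n$, $k$-SUM has a comparison decision tree of depth
$O(k\log(2k)\cdot n\log n)$. Its queries are $2k$-sparse, with coefficients in
$\{-1,0,1\}$.
\end{theorem}

With $k$-sparse queries, $\Omega(n^{\lceil k/2\rceil})$ of them are
needed~\cite{Eri}. Gr{\o}nlund and Pettie~\cite{GP} beat this for odd $k$ using
$(2k-2)$-sparse queries, and Ezra and Sharir~\cite{ES} reached $O(n^2\log^2n)$
for fixed $k$ using unrestricted ones. The bound $O(kn\log^2n)$ of~\cite{KLM} is,
to our knowledge, the best previous one, and Theorem~\ref{thm:ksum} implies it
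for every $k$. For fixed $k\ge2$ our depth $O(n\log n)$ is optimal among all
linear decision trees, by the component-counting argument of Dobkin and
Lipton~\cite{DL}. The case $k=3$ was conjectured in~\cite[Section~6]{KLM}.

\subsubsection{Sorting $A+B$}

List two sets $A,B$ of $n$ reals as $x=(a_1,\dots,a_n,b_1,\dots,b_n)$. To sort
$A+B$, take for $H$ the coefficient vectors of the forms
$a_i+b_j-a_{i'}-b_{j'}$. Here $w=4$ and $|H|\le n^4$.

\begin{theorem}\label{thm:sort}
The sumset $A+B$ can be sorted with $O(n\log n)$ label and comparison queries for
this $H$, each of them $8$-sparse.
\end{theorem}

Fredman~\cite{Fre} showed that $\Theta(n^2)$ queries are needed if one may only
compare elements of $A+B$. The bound in~\cite{KLM} is $O(n\log^2n)$.\footnote{That
bound is stated with coefficients in $\{-1,0,1\}$, whereas a difference of two
vectors in $H$ may have an entry $\pm2$. The stated form also follows from
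Corollary~\ref{cor:general}. A random $\sigma\in\{\pm1\}^{2n}$ agrees with a given
$h\in H$ on the support of $h$ with probability at least $1/16$. Hence $H$ splits
into $O(\log n)$ classes, each agreeing with one $\sigma$. Differences within a
class lie in $\{-1,0,1\}^{2n}$, and each class costs $O(n\log n)$ queries.}

\subsubsection{NP-hard problems}

For SUBSET-SUM take $H=\{0,1\}^n\setminus\{0\}$, so that $w=n$ and $|H|<2^n$.

\begin{theorem}\label{thm:subsetsum}
SUBSET-SUM on $n$ reals has a comparison decision tree of depth $O(n^2\log n)$,
with coefficients in $\{-1,0,1\}$.
\end{theorem}

Polynomial depth was first achieved by Meyer auf der Heide~\cite{MadH}. Our bound
equals that of~\cite{KLM}, so here only the proof is new.

\subsection{General framework}

The next two definitions come from~\cite{KLMZ,KLM}. For $S\subset\R^n$, write
$y\sim_S x$ if $x$ and $y$ order the values of $S\cup\{0\}$ in the same way, ties
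included. Equivalently, no label or comparison query on $S$ tells $x$ from $y$.

\begin{definition}[Inference]
The set $S$ \emph{infers $h$ at $x$} if $\sign\ip{h,y}=\sign\ip{h,x}$ whenever
$y\sim_S x$.
\end{definition}

A set infers each of its own elements. Inference is also \emph{monotone}:
whatever $S$ infers at $x$, every superset of $S$ infers at $x$.

\begin{definition}[Inference dimension]
The \emph{inference dimension} of $H$ is the least $d\ge1$ such that, for all $x$,
every $S\subseteq H$ with $|S|\ge d$ has an element $h$ that $S\setminus\{h\}$
infers at $x$.
\end{definition}

Short integer vectors have small inference dimension.

\begin{theorem}\label{thm:infdim}
Let $w\ge1$. If $H\subset\Z^n$ and $\|h\|_1\le w$ for all $h\in H$, then $H$ has
inference dimension at most $4n\log(16w)+1$.
\end{theorem}

Small inference dimension, in turn, gives a shallow tree.

\begin{theorem}\label{thm:det}
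If a finite set $H\subset\R^n$ has inference dimension $d$, then $\A{H}$ has a
comparison decision tree of depth at most $20\,d\,\lceil\log(|H|+1)\rceil$.
\end{theorem}

This implies both general bounds of~\cite{KLM}, namely
$O((d+n\log d)\log|H|)$ with randomness and $O((d+n\log(nd))\log|H|)$ without it.

\begin{corollary}\label{cor:general}
Let $H\subset\Z^n$ with $|H|\ge2$. If $\|h\|_1\le w$ on $H$, then $\A{H}$ has a
comparison decision tree of depth $O(n\log(2w)\log|H|)$. If $\|h\|_\infty\le w$ on
$H$, it has one of depth $O(n\log(2nw)\log|H|)$.
\end{corollary}

\begin{proof}
Combine Theorems~\ref{thm:infdim} and~\ref{thm:det}. For the second statement, use
$\|h\|_1\le n\|h\|_\infty$.
\end{proof}

\paragraph{Relation to earlier proofs.}
The tree of~\cite{KLM} works in rounds, and each round sorts a new sample that
must infer a constant fraction of the remaining vectors \emph{at every input}.
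Such a sample is found by proving a bound in expectation, converting it to a bound
in probability, and then applying double sampling and a Chernoff bound. Each round
also calls Fredman's sorting theorem.

We need no such sample. Choosing one vector at a time lets us count the possible
runs directly, and the count is strong enough for one union bound over all inputs
(Section~\ref{sec:random}). Keeping one sorted list means that the information
cost of sorting is paid once rather than in every round. Nothing is used as a
black box.

Several ingredients are borrowed. Theorem~\ref{thm:infdim} and its pigeonhole
argument are from~\cite{KLM}; we only shorten the proof, by removing the separate
case of vectors with value zero. That few elements of a set escape inference by
the others is also observed there. Counting orderings from the last element is
backwards analysis~\cite{Sei}, and skipping points whose label is implied is the
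selective sampling of Cohn, Atlas and Ladner~\cite{CAL}. Insertion at a weighted
median is Fredman's idea~\cite{Fre}, and Chan and Zheng~\cite{CZ} amortize it over
a whole algorithm as we do. In other directions, the method of~\cite{KLM} was
turned into a data structure in~\cite{EHKS}, and nearly optimal randomized trees
for arbitrary $H$, with unrestricted queries, were given in~\cite{HKLM}.

\paragraph{Paper organization.}
Section~\ref{sec:prelim} counts the inputs that queries can distinguish.
Section~\ref{sec:infdim} proves Theorem~\ref{thm:infdim}.
Section~\ref{sec:random} analyzes a scan of $H$ in random order, and
Section~\ref{sec:det} deduces Theorem~\ref{thm:det}. Section~\ref{sec:open} lists
what remains open.

\section{Preliminaries}\label{sec:prelim}

We use a standard bound on the number of cells in an arrangement.

\begin{lemma}\label{lem:cells}
On a real vector space of dimension $r$, any $m$ linear forms take at most
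$(2m+1)^r$ sign patterns.
\end{lemma}

\begin{proof}
Induct on $m$. The case $m=0$ is trivial, and a zero form adds no patterns. The
sign patterns of the first $m-1$ forms divide the space into convex cells. A
nonzero $m$-th form splits a cell only if the cell meets its kernel, which has
dimension $r-1$, and it splits it into at most three parts. This gives at most
$(2m-1)^r+2(2m-1)^{r-1}\le(2m+1)^r$ patterns.
\end{proof}

Let $H$ be finite with inference dimension $d$, and put
$L:=\lceil\log(|H|+1)\rceil$. Fix a set $X\subset\R^n$ with one point from each
class of $\sim_H$. Inputs in the same class give the same answers to all queries,
and the same inferences from every $S\subseteq H$. So it is enough to treat inputs
$x\in X$.

\begin{corollary}\label{cor:X}
$|X|\le 2^{2dL}$.
\end{corollary}

\begin{proof}
In a linearly independent set, no vector is inferred by the others at $x=0$, since
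some $y$ is orthogonal to the others but not to it. Hence the span of $H$ has
dimension less than $d$. The classes are the sign patterns, on this span, of
$m\le\binom{|H|+1}{2}$ differences of elements of $H\cup\{0\}$. Now apply
Lemma~\ref{lem:cells}, with $2m+1\le(|H|+1)^2\le2^{2L}$.
\end{proof}

\section{Bounding the inference dimension}\label{sec:infdim}

\restate{Theorem~\ref{thm:infdim}}{Let $w\ge1$. If $H\subset\Z^n$ and
$\|h\|_1\le w$ for all $h\in H$, then $H$ has inference dimension at most
$4n\log(16w)+1$.}

\begin{proof}
Let $m=\lfloor2n\log(16w)\rfloor+1$. Fix $x$ and $S\subseteq H$ with
$|S|\ge2m-1$. Replacing $x$ by $-x$ changes no inference, so we may assume that
$S$ has distinct elements $h_1,\dots,h_m$ with
\[
0\le\ip{h_1,x}\le\dots\le\ip{h_m,x}.
\]
Put $h_0=0$ and $g_i=h_i-h_{i-1}$, so that $\ip{g_i,x}\ge0$.

The $2^m$ subset sums of $g_1,\dots,g_m$ are integer vectors of $\ell_1$ norm at
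most $2wm$. To count such vectors let $q=2^{-1/(4w)}$, and note that
$1-q\ge1/(8w)$. Their number is at most
\[
q^{-2wm}\sum_{v\in\Z^n}q^{\|v\|_1}
=2^{m/2}\Bigl(\frac{1+q}{1-q}\Bigr)^n\le2^{m/2}(16w)^n<2^m .
\]
So two subset sums coincide. Subtracting them gives $\sum_{i\le p}\alpha_ig_i=0$
for some $p$, with all $\alpha_i\in\{-1,0,1\}$ and $\alpha_p=-1$. Add this
relation to $h_p=\sum_{i\le p}g_i$ to get
\[
h_p=\sum_{i<p}(1+\alpha_i)\,g_i .
\]
Queries on $\{h_1,\dots,h_{p-1}\}$ reveal the sign of each $\ip{g_i,x}$ with
$i<p$. These signs and the coefficients $1+\alpha_i$ are nonnegative, so together
they determine the sign of $\ip{h_p,x}$. By monotonicity, $S\setminus\{h_p\}$
infers $h_p$ at $x$.
\end{proof}

\section{Scanning in a random order}\label{sec:random}

Let $H$, $d$ and $L$ be as in Section~\ref{sec:prelim}. Given an ordering $\pi$ of
$H$ and an input $x$, the \emph{scan} starts with $S=\emptyset$, goes through $H$
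in the order $\pi$, and adds $h$ to $S$ unless $S$ already infers $h$ at $x$. Let
$t(\pi,x)$ be the final size of $S$.

\begin{lemma}\label{lem:scan}
For every $x$, a uniformly random ordering $\pi$ satisfies
$\E\bigl[2^{t(\pi,x)}\bigr]\le2^{6dL}$.
\end{lemma}

Fix $x$; all inferences in this section are at $x$. Call a sequence \emph{fresh}
if no term is inferred by the set of terms before it. The key point is that only
few of the $a!$ orderings of a large $a$-element set are fresh.

\begin{claim}\label{claim:fresh}
A subset of $H$ of size $a$ has at most $d^a$ fresh orderings.
\end{claim}

\begin{proof}
Call the subset $F$, and let $B$ consist of those $h\in F$ that
$F\setminus\{h\}$ does not infer. By monotonicity no element of $B$ is inferred by
the rest of $B$, so $|B|<d$. A fresh ordering of $F$ ends with an element of $B$,
preceded by a fresh ordering of the other $a-1$ elements. The claim follows by
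induction.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:scan}]
Call $h\in H$ \emph{open} if the current $S$ does not infer it. The set of open
vectors only shrinks, and it contains no vector that has been scanned. Given the
scan so far, the unscanned vectors are in uniformly random order. Hence the next
vector added to $S$ is uniform among the open ones.

Divide the scan into stages. A stage that starts with a nonempty open set $U$ ends
as soon as at most $|U|/2$ vectors are open. There are at most $L$ stages, since
$|H|<2^L$.

Condition on the scan before some stage, and let $\tau$ be the number of vectors
added in that stage. If $\tau\ge a$, then by monotonicity the first $a$ of them
form a fresh sequence in $U$. By Claim~\ref{claim:fresh} there are at most
$\binom{|U|}{a}d^a$ such sequences. Each occurs with probability at most
$(2/|U|)^a$, because every choice in the stage is made among more than $|U|/2$
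vectors. Therefore
\[
\Pr[\tau\ge a]\le\binom{|U|}{a}\,d^a\Bigl(\frac{2}{|U|}\Bigr)^a\le\frac{(2d)^a}{a!},
\qquad\text{so}\qquad
\E[2^\tau]\le\sum_{a\ge0}\frac{(4d)^a}{a!}=e^{4d}\le2^{6d}.
\]
This holds whatever happened before the stage, and a stage that does not occur has
$\tau=0$. So the bounds for the $L$ stages multiply.
\end{proof}

\section{Deterministic comparison decision tree}\label{sec:det}

\restate{Theorem~\ref{thm:det}}{If a finite set $H\subset\R^n$ has inference
dimension $d$, then $\A{H}$ has a comparison decision tree of depth at most
$20dL$, where $L=\lceil\log(|H|+1)\rceil$.}

By Corollary~\ref{cor:X} and Lemma~\ref{lem:scan}, the expectation of
$\sum_{x\in X}2^{t(\pi,x)}$ is at most $2^{8dL}$. So we can fix one ordering $\pi$
with
\begin{equation}\label{eq:good}
t(\pi,x)\le8dL\qquad\text{for all }x\in X.
\end{equation}

The tree performs this scan while keeping $S\cup\{0\}$ sorted by value, ties
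included. If the list has $m$ distinct values, a new vector has $2m+1$ possible
\emph{positions}, ordered from left to right: the $m$ values and the $m+1$ open
intervals around them. Throughout, $V$ denotes the set of points of $X$ that agree
with all answers received so far. All $y\in V$ sort the list in the same way, and
each of them assigns a position to the new vector.

\begin{tcolorbox}
\begin{center}{\bf Comparison decision tree for $\A{H}$}\end{center}
Input: $x\in X$\\
Output: $\A{H}(x)$
\begin{enumerate}
\item[(1)] Set $S=\emptyset$.
\item[(2)] For each $h\in H$ in the order $\pi$: if $S$ infers $h$ at $x$, record
the inferred sign. Otherwise:
\begin{enumerate}
\item[(2.1)] Choose a median position $p$: at most half of $V$ places $h$ to the
left of $p$, and at most half places it to the right.
\item[(2.2)] Compare $h$ with the one or two list elements that define $p$.
\item[(2.3)] If $h$ is at position $p$, add it to $S$ there and record its sign.
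If not, return to (2.1) with the updated $V$.
\end{enumerate}
\item[(3)] Output the recorded signs.
\end{enumerate}
\end{tcolorbox}

\paragraph{Analysis.}
The sorted list determines the $\sim_S$ class of $x$, so the test in step (2)
needs no queries. The sign of an inserted vector is given by its position relative
to $0$. Thus every recorded sign is correct.

Each execution of (2.2) makes at most two queries, and reveals whether $h$ is at
$p$, to its left or to its right. The first outcome adds a vector to $S$, so
by~\eqref{eq:good} it occurs at most $8dL$ times. Either of the other two discards
at least half of $V$. Since $V$ starts as $X$, never grows and always contains
$x$, these outcomes occur at most $\log|X|\le2dL$ times in the entire run. The
depth is therefore at most $2(8dL+2dL)=20dL$. \qed

\section{Further research}\label{sec:open}

\paragraph{Uniform computation.}
Our tree consults the exponentially large set $X$, so it gives no fast algorithm.
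The truly subquadratic algorithm for $3$-SUM presented by Alman and Vassilevska
Williams~\cite{AV} uses different methods. We do not know whether inference can
help to improve it.

\paragraph{Optimal bounds.}
It is conjectured in~\cite{KLM} that $O(n\log|H|)$ label and comparison queries
suffice for every $H\subset\{-1,0,1\}^n$. Corollary~\ref{cor:general} proves this
for vectors of bounded support size. For dense vectors the factor $\log w$ from
Theorem~\ref{thm:infdim} remains, and so does the following case of their
conjecture.

\begin{open}
Does SUBSET-SUM on $n$ reals have a comparison decision tree of depth $O(n^2)$?
\end{open}

\end{document}
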